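\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\Fo}{F_{\mathrm{out}}}
\newcommand{\Fi}{F_{\mathrm{in}}}
\DeclareMathOperator{\vol}{vol}

\title[Ergodic measures, hyperellipticity and spin]{Hausdorff dimension of
interval exchanges with many ergodic measures: hyperellipticity and spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the minimal interval exchanges with a fixed nondegenerate
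permutation of genus $g$ and exactly $k$ ergodic measures, where $2\le k\le g$.
We prove that their Hausdorff codimension is $(k-1)/2$ in the hyperelliptic
Rauzy classes. In the other classes it is $1/2$, except when $k=g$ and the spin
parity is even, in which case it is $1$. We deduce the dimension of the set of
directions with $k$ ergodic measures on almost every translation surface.
\end{abstract}
\maketitle

\section{Introduction}

An \emph{interval exchange transformation} $T_\lambda$ cuts an interval into $d$
pieces of lengths $\lambda\in\R_+^d$ and rearranges them by a permutation $\pi$.
Let $\pi$ be irreducible and \emph{nondegenerate}, meaning that the translation
surfaces which suspend $T_\lambda$ have no removable singularities. These
surfaces lie in a connected component $\cC$ of a stratum $\mathcal H(\kappa)$ of
some genus $g$. By Kontsevich and Zorich \cite{KZ}, a component that is not
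hyperelliptic is determined by $\kappa$ and, if all zeros have even order, by
its spin parity.

A minimal $T_\lambda$ has at most $g$ ergodic probability measures
\cite{Ka,Ve1}. For $2\le k\le g$ put
\[
\cN_k(\pi)=\{\lambda\in\R_+^d: T_\lambda\text{ is minimal and has exactly $k$
ergodic measures}\},
\]
and let $\Delta$ be the simplex $\sum\lambda_\alpha=1$. For a translation
surface $X$, let $\Theta_k(X)$ be the set of directions that contain no saddle
connection and carry exactly $k$ ergodic measures.

\begin{definition}
For $2\le k\le g$, set
\[
m(\cC,k)=\begin{cases}
k-1&\text{if $\cC$ is hyperelliptic},\\
2&\text{if $\cC$ is not hyperelliptic, has even spin, and $k=g$},\\
1&\text{otherwise}.
\end{cases}
\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible nondegenerate permutation on $d$ letters with
component $\cC$, and let $2\le k\le g$. Then
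\[
\dim_H\bigl(\cN_k(\pi)\cap\Delta\bigr)=d-1-\frac{m(\cC,k)}2 .
\]
\end{theorem}

For the symmetric permutation the dimension is therefore $d-(k+1)/2$. For
$g\ge4$, the three values at $k=g$ are distinct, so the dimension detects both
hyperellipticity and even spin. The same distinction is visible on a single
typical surface.

\begin{theorem}\label{thm:directions}
Let $m=m(\cC,k)$. For Masur--Veech almost every $X\in\cC$, the set
$\Theta_k(X)$ has Hausdorff dimension $1/2$ if $m=1$, has dimension $0$ if
$m=2$, and is empty if $m\ge3$.
\end{theorem}

Thus on a typical surface in a hyperelliptic component, of any genus, no
direction without saddle connections has more than three ergodic measures. We do
not decide whether $\Theta_k(X)$ is empty when $m=2$.

Geometrically, $m(\cC,k)$ is the number of independent saddle connections that
must be short in order to split a surface of $\cC$ into $k$ pieces carrying
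different measures. Each of them costs $1/2$ in dimension.

For the lower bound we follow the scheme of Wei and Yang \cite{WY}. We build a
tree of splittings of one fixed kind, generated by Dehn twists at scales
$H,H^r,H^{r^2},\dots$, in which every normal node has many normal children; see
Theorem~\ref{thm:children}. They work on one surface and secure normality by
choosing among three twist parameters. Here all the lengths vary, so normal
children can be prescribed directly. In exchange, the Cantor set is far from
conformal, and we estimate its dimension by comparing volumes. For the upper
bound we show that $k$ measures force $m(\cC,k)$ independent short saddle
connections (Proposition~\ref{prop:short}), and apply a counting theorem of
Eskin, Mirzakhani and Rafi \cite{EMR}.

\subsection{History}
Almost every interval exchange is uniquely ergodic, by Masur \cite{Ma1} and
Veech \cite{Ve2}. Minimal examples with several measures were given by Sataev
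\cite{Sa} and Keane \cite{Ke}, among others, and Fickenscher \cite{Fi} showed
that $g$ measures occur in every Rauzy class. Masur and Smillie \cite{MS} proved
that the nonergodic directions on a typical surface have positive dimension, and
Masur \cite{Ma2} bounded this dimension by $1/2$. Cheung \cite{Ch} showed that
the bound is attained.

Athreya and Chaika \cite{AC} for $d=4$, and Chaika and Masur \cite{CM} for all
hyperelliptic classes, proved that the non-uniquely ergodic interval exchanges
have dimension $d-3/2$. The examples of \cite{CM} have exactly two measures, and
that paper asks for the dimension when there are $k$.
Theorem~\ref{thm:main} answers this question class by class. The value $d-3/2$
does not persist in the classes they studied once $k\ge3$.

Recently Wei and Yang \cite{WY} obtained dimension $1/2$ for the non-uniquely
ergodic directions on every non-lattice surface of a nonsquare eigenform locus
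in $\mathcal H(1,1)$. Wei \cite{Wei} obtained it almost everywhere in one
nonhyperelliptic component of each $\mathcal H(g-1,g-1)$. His cyclic splittings
into $g$ tori are the closest precedent for our case $m=1$, although his theorem
does not count measures.

Several other ingredients are borrowed. Twisting a splitting goes back to Cheung
and Masur \cite{CheM}, and inducing on one part of an exchange while the rest
waits is used in \cite{CM}. Our splittings model configurations of Eskin, Masur
and Zorich \cite{EMZ}, and the block permutations of Section~\ref{sec:classes}
adapt those of \cite{Zo,Fi}. The limit argument of Section~\ref{sec:upper} is a
version of Masur's criterion \cite{Ma2,McM}, and the deformations used there are
related to the tremors of \cite{CSW}.

\section{Splittings and Dehn twists}\label{sec:split}

We write $|\cdot|$ for the $\ell^1$ norm and $\sigma_j(M)$ for the $j$-th
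singular value. The letters $c,C$ denote positive constants that depend only on
the permutations in use.

A \emph{band system} has finitely many letters and finitely many switches. Each
switch has a top word and a bottom word. Each letter occurs once among the top
words and once among the bottom words. A \emph{weight} is a positive vector
$\lambda$ for which the two words of every switch have the same total weight.
Each switch then becomes an interval starting at $0$, partitioned in two ways,
and $T_\lambda$ translates the top interval of each letter onto its bottom
interval. A permutation is a band system with one switch.

A \emph{move} takes place at a switch whose words end in different letters. One
of these, $\alpha$, \emph{wins}. The other, $\beta$, is removed from its word
and inserted directly after $\alpha$ in the word of the same kind (top or
bottom) that contains $\alpha$. If $\lambda'$ is a weight for the new system,
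then $\lambda=\lambda'+\lambda'_\beta e_\alpha$ is a weight for the old one.
Moreover $T_{\lambda'}$ is the first return map of $T_\lambda$ after
$\lambda_\beta$ is cut off the right end of the switch. With one switch this is
Rauzy induction.

A path $\gamma$ of moves thus has a nonnegative unimodular matrix $M_\gamma$
with $\lambda=M_\gamma\lambda'$. Each move adds the column of the winner to that
of the loser. The column $M_\gamma e_\alpha$ counts the letters visited by the
tower over $\alpha$. By induction on the path,
\begin{equation}\label{eq:edge}
\parbox{0.8\textwidth}{the left edge of the tower over $\alpha$ passes through
the left endpoint of the original top interval of $\alpha$.}
\end{equation}

Passing to towers and first return maps in this way preserves minimality and the
number of ergodic measures. Hence $\dim_H\cN_k(\pi)$ is constant on each
extended Rauzy class, which is generated by moves at either end of the interval.
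These classes correspond to the components $\cC$ \cite{Ve3,KZ}.

For a permutation $\pi$, let $\Theta_\pi$ be its cone of suspension data, and
let $\Delta_\gamma$ be the projectivization of $M_\gamma\R_+^d$.

\begin{theorem}[{\cite[Section 4]{AGY}}]\label{thm:AGY}
Every irreducible permutation $\pi$ on $d\ge2$ letters has a loop $w$ and a
countable set $\mathcal L$ of loops, each equal to $w$ or of the form
$w\gamma'w$, such that:
\begin{enumerate}
\item $M_w$ is positive, and $M_w^{-1}$ maps
$\overline{\Theta}_\pi\setminus\{0\}$ into $\Theta_\pi$.
\item The simplices $\Delta_{\gamma w}$, $\gamma\in\mathcal L$, partition
$\Delta_w$ up to a null set. The map of $\Delta_w$ given on $\Delta_{\gamma w}$
by $M_\gamma^{-1}$ has an ergodic invariant probability measure $\nu$ with
density bounded above and below.
\item The function $\varphi(\lambda)=-\log|M_\gamma^{-1}\lambda|$ satisfies
$\varphi\ge c$ and $\int e^{c\varphi}\,d\nu<\infty$.
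\end{enumerate}
\end{theorem}

If $\gamma$ is a concatenation of $n$ loops of $\mathcal L$, then all entries of
$M_\gamma$ are comparable. So $\Delta_{\gamma w}$ has measure comparable to
$\|M_\gamma\|^{-d}$, and on it the $n$-th Birkhoff sum of $\varphi$ is
$\log\|M_\gamma\|+O(1)$.

\begin{lemma}\label{lem:free}
Let $\pi$ be as in Theorem~\ref{thm:AGY}. For large $R$ there is a family
$\mathcal A(R)$ of at least $R^{d-o(1)}$ loops at $\pi$, none an initial segment
of another, whose matrices $A$ have all entries in $[cR,CR]$ and satisfy
$\sigma_2(A)\le CR^{1-c}$.
\end{lemma}

\begin{proof}
Fix $0<\eta<1/4$ and put $n=\lfloor(1-\eta)\log R/\int\varphi\,d\nu\rfloor$.
Almost every $\lambda\in\Delta_w$ lies in $\Delta_{\gamma w}$ for a unique
concatenation $\gamma$ of $n$ loops of $\mathcal L$. By the ergodic theorem,
$R^{1-2\eta}\le\|M_{\gamma w}\|\le R$ on a set of measure at least $1/2$. So at
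least $cR^{(1-2\eta)d}$ such loops $\gamma w$ occur, and their simplices are
disjoint. Append copies of $w$ to each until the norm exceeds $R$. The result
contains $n$ disjoint copies of $w$, each contracting the Hilbert metric by a
fixed factor. Hence its columns lie within angle $CR^{-c}$ of each other, with
$c$ independent of $\eta$. Let $\eta\to0$ slowly as $R\to\infty$.
\end{proof}

\begin{definition}[Splitting]
Take irreducible permutations $B_1,\dots,B_p$ with at least two letters each,
called \emph{blocks}, and some further single letters, called \emph{cylinders}.
Give each block and each cylinder a switch, and join the switches by $m$
\emph{cycles}. For $l<m$, cycle $l$ visits $B_1$ and one cylinder of its own.
Cycle $m$ visits, once each, all blocks and all remaining cylinders, of which
there is at least one. Each step of a cycle is a new \emph{flux letter}, placed
in the top word of the switch it leaves and the bottom word of the switch it
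enters. The words of a cylinder $s$ and of a block $B$ are
\[
\begin{pmatrix}s\ \Fo\\ \Fi\ s\end{pmatrix},\qquad
\begin{pmatrix}U\,\beta\,\Fo\,U'\\ \Fi\,B^{\mathrm{bot}}\end{pmatrix}.
\]
Here $B^{\mathrm{bot}}$ is the bottom word of $B$, its last letter is $\beta$,
and $U\beta U'$ is the top word of $B$. The word $\Fo$ lists the outgoing flux
letters by increasing $l$, and $\Fi$ lists the incoming ones by decreasing $l$.
This band system is called a \emph{splitting}.
\end{definition}

The word $U'$ is nonempty by irreducibility. All letters of cycle $l$ have the
same weight $\xi_l$, and there is no other constraint. So the weights span a
space $\R^d$ with a basis consisting of the vectors $e_\alpha$, for $\alpha$ a
block letter or a cylinder, and the sums $f_l$ of the letters of each cycle. We
write matrices of loops in this basis, and $V_+$ for the nonnegative cone. Put
\[
V^\flat=\{x>0:\ x_s<\xi_l(x)\text{ for each $l$ and each cylinder $s$ on cycle }l\}.
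\]
The letters of one block form a \emph{type}, and so do the cylinders on one
cycle. There are $k=p+m$ types.

For permutations $B,B'$, possibly reducible, $B\oplus B'$ concatenates their
words. The permutation $B^+$ has a new letter at the right end of the top word
and at the left end of the bottom word; it is always irreducible. We write
$B^{+j}$ for iterates. Then $S_j=\emptyset^{+j}$ is the symmetric permutation on
$j$ letters.

Given a splitting, list the switches along cycle $m$, starting at a cylinder.
Write $S_1$ for each cylinder and replace $B_1$ by $B_1^{+(2m-2)}$. If $B$ is
the direct sum of this list, we call $\pi_0=B^+$ the \emph{associated
permutation}. It has $d$ letters.

\begin{lemma}\label{lem:assoc}
There is a linear isomorphism $L$ of $\R^d$ such that, for $x\in V^\flat$, the
map $T_x$ is minimal with exactly $k$ ergodic measures if and only if
$Lx\in\cN_k(\pi_0)$.
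\end{lemma}

\begin{proof}
The splitting arises from the system with top words $U\beta U'\Fo$ by letting
each $\beta$ win over $\Fo$. So $T_x$ is a first return map of an exchange for
that system. We induce this exchange in two steps.

First delete the switch of the cylinder $s$ on each cycle $l<m$. An excursion
through it exchanges two pieces of the outgoing interval at $B_1$, of lengths
$x_s$ and $\xi_l-x_s$. This turns $B_1$ into $B_1^{+(2m-2)}$. Next delete the
top intervals of all letters of cycle $m$ except the one entering the first
switch, and concatenate the switches. The return map is the exchange $B$
followed by a shift by $\xi_m$, and it sends the remaining flux interval from
the right end to the left end. Its permutation is $\pi_0$, and its lengths are
an invertible linear function of $x$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $A$ be the matrix of a loop at $B_i$. The loop lifts to a loop at the
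splitting which acts by $A$ on the letters of $B_i$. The lift adds to $f_l$, for
each cycle $l$ through $B_i$, a nonnegative vector bounded by a column of $A$.
It fixes the other basis vectors.
\end{lemma}

\begin{proof}
Let $\beta'$ be the first letter of $U'$. Perform the moves of the loop at the
switch of $B_i$. Whenever $\beta'$ loses as the last top letter, let the same
winner also win over the letters of $\Fo$. Then $\Fo$ stays directly before
$\beta'$, and $\Fi$ is never involved. Each letter of $\Fo$ receives only
columns that $\beta'$ receives.
\end{proof}

The single move in which a cylinder $s$ on cycle $l$ wins is also a loop. It
adds $e_s$ to $f_l$.

\subsection{Dehn twist}
The next loop is the Dehn twist about the closed curve formed by a cycle.

\begin{lemma}\label{lem:twist}
Suppose that, at every switch on a cycle, its outgoing letter is last in the top
word. At each such switch, call the bottom letters to the right of its incoming
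letter the \emph{queue}. There is a loop in which each letter of each queue
loses once to each letter of the cycle, and no other letter loses.
\end{lemma}

\begin{proof}
When an outgoing letter wins, the rightmost letter of its queue moves to the
left end of the next queue. Go once round the cycle, letting each outgoing
letter win over the letters that formed its queue at the start of the round.
This moves every queue to the next switch and preserves its order. Repeat as
many times as the cycle has switches.
\end{proof}

For an integer $N\ge2$, let $Z_{N,l}$ be the matrix of the following loop at the
splitting.
\begin{enumerate}
\item In every block, the last top letter wins $N^2$ times over each letter that
follows it in the bottom word. These letters include $\beta$ and no flux letter.
\item In every block on cycle $l$, the letter $\beta$ wins over $U'$ and then
over the outgoing letters of the cycles $l'>l$.
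\item Perform the Dehn twist about cycle $l$, whose outgoing letters are now
last.
\item In every block on cycle $l$, the letter $\beta$ wins over the remaining
outgoing letters. This restores the top word.
\item In every block, perform the lift of the loop $w$ of
Theorem~\ref{thm:AGY}.
\end{enumerate}
Put $Z_N=Z_{N,1}\cdots Z_{N,m}$, so that $\|Z_N\|\le CN^{2m}$. No cylinder wins
in this loop. The queues in step (3) contain all letters of $B_1$ and all
cylinders on cycle $l$. Therefore, if $x\in V_+$ and $z=Z_Nx$, then
\begin{equation}\label{eq:Z}
z_s=x_s,\qquad \xi_l(z)\ge x_s+\max_{\alpha\in B_1}x_\alpha,\qquad
\min_{\alpha\in B_i}z_\alpha\ge\max_{\alpha\in B_i}x_\alpha
\end{equation}
for every cylinder $s$ on cycle $l$ and every block $B_i$. In particular $Z_N$
maps positive vectors into $V^\flat$.

\section{Splittings in each component}\label{sec:classes}

In this section we find splittings with prescribed zeros and spin parity.

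Let $B$ be a permutation on $n$ letters, possibly reducible. Denote the gaps of
its top and bottom words by $t_0,\dots,t_n$ and $b_0,\dots,b_n$. For each
letter, join the two gaps on its left, and join the two gaps on its right. The
resulting graph consists of circles and two paths. The \emph{order} of a circle
is its number of top gaps minus one. Let $\cZ$ be the multiset of these orders.

If the paths join $t_0$ to $b_0$ and $t_n$ to $b_n$, and contain $a$ and $b$
interior top gaps, we say that $B$ has \emph{profile} $(a,b;\cZ)$. Otherwise
they join $t_0$ to $t_n$ and $b_0$ to $b_n$. Then the profile is $(a;\cZ)$,
where the two paths contain $a-1$ interior top gaps in all. The numbers before
the semicolon are the \emph{ends}; together with the elements of $\cZ$ they are
the \emph{entries}. The profiles of $\emptyset,S_1,S_2,S_3$ are
$(0),(0,0),(2),(1,1)$, with $\cZ$ empty.

Define a quadratic form on vectors $v\in\mathbb F_2^n$ by
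$Q(v)=\sum v_\alpha+\sum v_\alpha v_{\alpha'}$. The second sum is over unordered
pairs of letters that occur in opposite orders in the two words. Put
\[
G_0(B)=\sum_v(-1)^{Q(v)},\qquad G_1(B)=\sum_v(-1)^{Q(v)+\sum v_\alpha}.
\]

\begin{lemma}\label{lem:calc}
\begin{enumerate}
\item The profile of $B\oplus B'$ is obtained by adding the last end of $B$ to
the first end of $B'$ and uniting the multisets. The sum moves into $\cZ$ if
both profiles have two ends.
\item If $B$ has profile $(a,b;\cZ)$, then $B^+$ has profile $(a+b+2;\cZ)$ and
$B^{+2}$ has profile $(a+1,b+1;\cZ)$. If $B$ has profile $(a;\cZ)$, then
$B^{+2}$ has profile $(a+2;\cZ)$.
\item $G_0$ and $G_1$ are multiplicative under $\oplus$, and passing from $B$ to
$B^+$ multiplies $G_0+iG_1$ by $1+i$.
\item The orders of the zeros of $(S_1\oplus B)^+$ are the entries of $B$. If
they are all even, the spin parity is odd when $G_1(B)>0$ and even when
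$G_1(B)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the direct sum joins the paths at one new interior top gap.

For (2), the new letter joins $t_n$, now interior, to the new left bottom gap,
and joins $b_0$ to the new right top gap. So a profile $(a,b;\cZ)$ becomes
$(a+b+2;\cZ)$, with $a$ interior top gaps on the path between the two top
corners. A profile $(a;\cZ)$ with $u$ such gaps becomes $(u+1,a-1-u;\cZ)$.

For (3), including the new letter in $v$ adds $1+\sum v_\alpha$ to $Q$.

For (4), recall that the singularities of a suspension are the circles obtained
after identifying $t_0=b_0$ and $t_n=b_n$, with the order computed from the
interior top gaps. So an irreducible permutation of profile $(a;\cZ)$ has zeros
of orders $a-2$ and $\cZ$. Now apply (1) and (2). The form $Q$ is the spin form
in the basis of curves dual to the letters \cite{Zo}, so the parity is odd
exactly when $G_0<0$. Finally, $S_1$ has $G_0=0$ and $G_1=2$, so
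$G_0((S_1\oplus B)^+)=-2G_1(B)$.
\end{proof}

Call a direct sum of copies of $S_1,S_2,S_3$ \emph{elementary}, and call the
summands $S_2,S_3$ \emph{tori}. The profile $(2h)$ is realized by $h$ copies of
$S_2$. Any profile $(a,b;\cZ)$ with $a,b\ge0$, positive $\cZ$ and total $2h$ is
also realized by an elementary sum with $h$ tori. To see this, list the entries
from $a$ to $b$. Between consecutive entries put $S_3$ if the sum so far is odd,
and $S_1$ if it is even. Fill in the rest with copies of $S_2$. If all entries
are even, no $S_3$ is used and $G_1>0$.

\begin{proposition}\label{prop:exist}
For every $\cC$ and $2\le k\le g$, there is a splitting with $k$ types and
$m(\cC,k)$ cycles whose associated permutation $\pi_0$ has the same zeros as
$\cC$, and the same parity when that is defined. If $\cC$ is hyperelliptic or
$k=2$, then $\pi_0$ belongs to $\cC$.
\end{proposition}

\begin{proof}
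Suppose $\pi$ has top word $\alpha P^{\mathrm{top}}\alpha'$ and bottom word
$\alpha'P^{\mathrm{bot}}\alpha$. One move takes it to $(S_1\oplus P)^+$. If
$\cC$ is hyperelliptic, apply this to $\pi=S_d$ and $P=S_{d-2}$. The splitting
has the single block $S_{d-2k+2}$ and $k-1$ cycles with one cylinder each. If
$k=2$, use \cite[Lemma 20]{KZ}: every extended Rauzy class of nondegenerate
permutations contains such a $\pi$ with $P$ irreducible. Take $P$ as the only
block, with one cycle and one cylinder.

In the other cases, put $h=g-k+1$ if $m(\cC,k)=1$, and $h=2$ if $m(\cC,k)=2$.
Take the elementary sum with entries $\kappa$ constructed above. It has $g-1$
tori. Write it as $B_0\oplus B'$, where $B_0$ ends with the $h$-th torus. Then
$B_0$ has profile $(2h)$ or $(a,b;\cZ)$ with $a,b\ge1$. We replace $B_0$ by an
irreducible permutation $P$, built from an elementary sum $D$.

\emph{Some zero has odd order.} Take $P=D^{+2}$, where $D$ has profile $(2h-2)$
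or $(a-1,b-1;\cZ)$ respectively.

\emph{The parity is odd.} Take $P=D^+$, where $D$ has profile $(2h-2,0)$ or
$(b-2,0;\cZ\cup\{a\})$. Since $D$ contains $S_1$, we have $G_0(D)=0$, and so
$G_1(P)=G_1(D)>0$.

\emph{The parity is even.} Here $h\ge2$. Take $P=D^{+4}$, where $D$ has profile
$(2h-4)$ or $(a-2,b-2;\cZ)$. Then $G_1(P)=-4G_1(D)<0$.

In each case $P\oplus B'$ has entries $\kappa$. By Lemma~\ref{lem:calc},
$\pi_0=(S_1\oplus P\oplus B')^+$ has the required zeros and parity. If
$m(\cC,k)=1$, the blocks are $P$ and the $k-2$ tori of $B'$, and the summands
$S_1$ are the cylinders. If $m(\cC,k)=2$, then $P$ is $S_2^{+2}$ or $S_3^{+2}$.
We then take $B_1=S_2$ or $S_3$, with a second cycle through it. This gives
$g-2$ blocks and $g$ types.
\end{proof}

\section{Tree structure of splittings}\label{sec:tree}

Fix a splitting with $m$ cycles and $k$ types, and fix $1<r<2$. Choose $N_0$
large and then $H_1$ much larger. Put
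\[
H_0=1,\qquad H_{j+1}=H_j^r\quad(j\ge1),\qquad N_j=2^jN_0 .
\]
At level $j$, the notation $a\lesssim b$ means $a\le H_j^{o(1)}b$ as
$j\to\infty$, uniformly over the nodes. Any fixed power of $N_1\cdots N_{j+1}$
is $\lesssim1$. We write $a\asymp b$ for $cb\le a\le Cb$.

\subsection{Inductive step}
The \emph{impurity} of a column $Me_\alpha$ is the fraction of its norm that
lies outside the coordinates of the type of $\alpha$. A nonnegative combination
of columns of one type has impurity at most the largest of theirs.

\begin{definition}[Normal matrix]
The matrix $M$ of a loop at the splitting is \emph{$j$-normal} if all its
columns have norm in $[c_0H_j,\,C_0N_j^{2m}H_j]$, and every column $Me_\alpha$
has impurity at most $\varepsilon_j=C_0\sum_{1\le i\le j}1/N_i$.
\end{definition}

The constants $c_0\le1\le C_0$ come from the next proof and depend only on the
splitting. The identity is $0$-normal. All $\varepsilon_j$ are less than
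$\varepsilon=C_0/N_0$, which is as small as we wish.

\begin{theorem}[Normal-child estimate]\label{thm:children}
Let $M$ be $j$-normal and put $R=H_{j+1}/H_j$. There is a nonempty finite family
of $\gtrsim R^{d-m}$ loop matrices $\Phi$ such that:
\begin{enumerate}
\item $\Phi$ preserves each $\xi_l$, and the cones $\Phi V^\flat$ are pairwise
disjoint;
\item $\|\Phi\|\lesssim R$ and $\sigma_{k+1}(\Phi)\lesssim R^{1-c}$;
\item the \emph{child} $M\Phi Z_{N_{j+1}}$ is $(j+1)$-normal.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $H=H_{j+1}$ and $N=N_{j+1}$. For each block put
$q_i=\sum_{\alpha\in B_i}|Me_\alpha|$, and choose any loop in the family
$\mathcal A(H/q_i)$ of $B_i$. Let $A_i$ be its matrix. For each cylinder $s$, on
cycle $l$ say, choose any integer $n_s$ with
\begin{equation}\label{eq:ns}
N^{2l-1}H\le n_s|Me_s|\le2N^{2l-1}H .
\end{equation}
Let $\Phi$ be the matrix of the path that runs through the lifts of these loops
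and then lets each $s$ win $n_s$ times. Blocks and cylinders have $d-m$ letters
in all, so there are $\gtrsim R^{d-m}$ choices.

No flux letter wins in $\Phi$, so each $\xi_l$ is preserved. If $x=\Phi z$ with
$z\in V^\flat$, then $n_s=\lfloor x_s/\xi_l(x)\rfloor$. The loop at $B_i$ is
also determined by $x$, since no loop of the family begins another. This proves
(1).

The norm bound in (2) is clear. Replace each $A_i$ by a nearest matrix of rank
one, and erase the columns of the cylinders. This changes $\Phi$ by
$\lesssim R^{1-c}$ and leaves a matrix of rank at most $p+m=k$, which proves
(2).

For (3), note that in $M\Phi$ the block columns have norm $\asymp H$ and
impurity at most $\varepsilon_j$. The cylinder columns are unchanged, so they
have norm at most $H$. We claim that just before the loop $Z_{N,l}$:
\begin{itemize}
\item the block columns have norm $\asymp N^{2l-2}H$;
\item for $l'\ge l$, the column of $f_{l'}$ is $\sum n_sMe_s+O(N^{2l-2}H)$, the
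sum being over the cylinders on cycle $l'$.
\end{itemize}
This holds for $l=1$ by Lemma~\ref{lem:lift}. Assume it for $l$.

Step (1) of $Z_{N,l}$ gives each $\beta$ a column of norm $\asymp N^{2l}H$,
using only columns of its own block. The only other column added to a block
column is that of $f_l$, in step (3), and its norm is $\asymp N^{2l-1}H$. Step
(5) adds the column of $\beta$ to every column of its block. So the block
columns end with norm $\asymp N^{2l}H$, and their impurity has grown by
$O(1/N)$.

The column of $f_l$ is unchanged until step (3), where it is added to the
cylinders on cycle $l$. These acquire norm $\asymp N^{2l-1}H$ and impurity at
most $\varepsilon_j+O(1/N)$, and they do not lose again. All flux columns change
by $O(N^{2l}H)$. This proves the claim for $l+1$, and after $l=m$ it proves (3).
\end{proof}

\subsection{The tree $\cT(r)$}
The root of $\cT(r)$ is the identity, and the children of a node are those given
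by Theorem~\ref{thm:children}. Let $\cT_j$ be the set of nodes at level $j$. For
$j\ge1$, write a node $M\in\cT_j$ as $M=M^-Z_{N_j}$. By \eqref{eq:Z} and
induction, the open cones $M^-V^\flat$ are pairwise disjoint, and each contains
the interior of $MV_+$.

\begin{lemma}\label{lem:linear}
For $M\in\cT_j$ the following hold.
\begin{enumerate}
\item $\sigma_{k+1}(M)\lesssim H_j^{1-c}$.
\item $\|M^{-1}\|\lesssim H_j$.
\item If $s$ is a cylinder on cycle $l$, then
$\xi_l(M^{-1}x)=|Me_s|\,(\xi_l(x)+\psi_l(x))$ for a linear form $\psi_l$ of norm
at most $C\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Norms of exterior powers are submultiplicative, so
Theorem~\ref{thm:children}(2) gives $\|\wedge^{k+1}M\|\lesssim H_j^{k+1-c}$. One
column of each type shows that $\|\wedge^kM\|\ge cH_j^k$. This proves (1).

The \emph{displacement} of a letter is its bottom position minus its top
position, a linear form in the weight. By \eqref{eq:edge}, each left endpoint of
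a top or bottom interval at level $j$ differs from an original endpoint by a sum
of displacements along part of a tower. So it is a linear form in $x$ of norm
$\lesssim H_j$. No block letter or cylinder is last in both of its words, and
$\xi_l$ is the bottom position of a cylinder. Hence every coordinate of
$M^{-1}x$ is a difference of two such endpoints, which proves (2).

At level $j$ the displacement of $s$ is $\xi_l(M^{-1}x)$. It is also the sum of
the original displacements along the tower over $s$. All but a fraction
$C\varepsilon$ of these belong to cylinders on cycle $l$ and equal $\xi_l(x)$.
This proves (3).
\end{proof}

\section{Cantor set and the lower bound}\label{sec:lower}

Let $\rho:\R^d\to\R^k$ add up the coordinates of each type. For a branch
$\bb=(M_j)$ of the tree, put $V_\bb=\bigcap_jM_jV_+$. For $j\ge1$, put
\[
E_j=\rho^{-1}\bigl([\tfrac12,3]^k\bigr)\cap\bigcup_{M\in\cT_j}MV_+ .
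\]
These sets are nested. They are bounded, because $\xi_l(x)\le x_s$ on the cones
of level one.

\begin{lemma}\label{lem:fibre}
For every branch $\bb$ the following hold.
\begin{enumerate}
\item $V_\bb$ spans a space of dimension $k$, on which $\rho$ has a uniformly
bounded inverse $y_\bb$, and $y_\bb([\frac12,3]^k)\subset V_\bb$.
\item If $v\in M_jV_+$ and $|v|\le1$, then
$|v-y_\bb(\rho v)|\lesssim H_j^{-c}$.
\item Every nonzero $x\in V_\bb$ is positive, and $T_x$ is minimal with exactly
$k$ ergodic measures.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_i$ be a limit point of normalized columns of type $i$. Then
$v_i\in V_\bb$, and $\rho(v_i)$ is within $C\varepsilon$ of the $i$-th basis
vector. If $v=M_ju$ with $u\ge0$ and $|v|\le1$, then $|u|\le C/H_j$. By
Lemma~\ref{lem:linear}(1), $v$ is within $\lesssim H_j^{-c}$ of a $k$-plane that
depends only on $M_j$. This applies to the $v_i$, which are uniformly
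independent. Assertions (1) and (2) follow.

In the passage from a node to a child, each flux letter loses to a letter of the
block or cylinder it leaves. Each block letter and each cylinder loses to all
letters of the cycles through it. Each block performs a positive loop. Since all
cycles pass through $B_1$, the product of a bounded number of consecutive
passages is positive on all letters.

It follows that $M_j^{-1}x>0$ for every $j$. It also follows that every orbit of
$T_x$ meets every floor of every tower of level $j$. The widths of these floors
tend to zero, so $T_x$ is minimal.

An invariant measure is determined by the masses of the floors, and these are
the weights $M_j^{-1}v$ for some $v\in V_\bb$. Conversely, each $v\in V_\bb$
assigns consistent masses to the floors. These masses tend to zero, so they
define a nonatomic invariant measure. The cone of invariant measures is thus
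isomorphic to $V_\bb$ and has dimension $k$.
\end{proof}

For $M\in\cT_j$, let $E(M)$ be the part of $E_{j+1}$ that lies in the cones of
the children of $M$. Put $\delta_j=H_j^{-2}$.

\begin{lemma}\label{lem:sep}
For large $j$, the sets $E(M)$ with $M\in\cT_j$ are at mutual distance
$\gtrsim\delta_j$. Each lies within $\lesssim\delta_jH_j/H_{j+1}$ of a linear
subspace of codimension $m$.
\end{lemma}

\begin{proof}
Let $x\in E(M)$, and write $x'=M^{-1}x=\Phi z'$, where $z'=Z_{N_{j+1}}x''$.
Normality of the child gives $|x''|\le C/H_{j+1}$, and so
$\xi_l(x')=\xi_l(z')\lesssim1/H_{j+1}$. By Lemma~\ref{lem:linear}(3),
\[
|\xi_l(x)+\psi_l(x)|\lesssim\frac1{H_jH_{j+1}}\qquad(1\le l\le m).
\]
These $m$ forms are uniformly independent, which proves the second assertion.

In $x=Mx'$ the flux columns contribute $o(1)$. The columns of types other than
$i$ contribute at most $C\varepsilon$ to the $i$-th coordinate of $\rho(x)$,
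which is at least $1/2$. So some letter of each type has
$x'_\alpha\gtrsim1/H_j$. For a cylinder $s$ on cycle $l$ we have
$x'_s=z'_s+n_s\xi_l(z')$ with $0\le z'_s\le\xi_l(z')$. By \eqref{eq:ns}, the
numbers $n_s$ on one cycle agree up to a factor $\lesssim1$. Hence
$x'_s\gtrsim1/H_j$ for every cylinder.

Put $z=Z_{N_j}x'=(M^-)^{-1}x$. By \eqref{eq:Z}, all coordinates of $z$ and all
differences $\xi_l(z)-z_s$ are $\gtrsim1/H_j$. Lemma~\ref{lem:linear}(2) gives
$\|(M^-)^{-1}\|\lesssim H_j$. So a ball of radius $\gtrsim\delta_j$ about $x$
lies in $M^-V^\flat$, and these cones are disjoint.
\end{proof}

\begin{theorem}\label{thm:lower}
If a splitting has $k$ types and $m$ cycles, then its associated permutation
satisfies $\dim_H\cN_k(\pi_0)\ge d-m/2$.
\end{theorem}

\begin{proof}
Choose a branch $\bb$ by picking children uniformly at random, and choose $t$
uniformly in $[1,2]^k$. Let $\mu$ be the law of $y_\bb(t)$, and let $E(r)$ be the
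set of all these points. By Lemma~\ref{lem:fibre}(2), $y_\bb$ is continuous in
$\bb$, so $E(r)$ is compact. A node of level $J$ is chosen with probability
$\lesssim H_J^{m-d}$.

Let $D$ be a ball of radius $\delta_n$, and let $D'$ be the concentric ball of
radius $C\delta_n$. Put $J=n+q$, where $q$ is fixed and $cr^q>2$ for the
constant $c$ of Lemma~\ref{lem:fibre}(2). Since $q$ is fixed, $\lesssim$ has the
same meaning at all levels between $n$ and $J$.

\medskip\noindent\textbf{Claim 1:
$\vol(D'\cap E_J)\lesssim\delta_n^d\,(H_n/H_J)^m$.}

Let $n\le j<J$ and $R=H_{j+1}/H_j$. By Lemma~\ref{lem:sep}, a ball of radius
$\delta_j$ meets $\lesssim1$ of the sets $E(M)$. It meets each of them in a set
of width $\lesssim\delta_j/R$ in $m$ directions. So its intersection with
$E_{j+1}$ is covered by $\lesssim R^{2d-m}$ balls of radius
$\delta_{j+1}=\delta_j/R^2$. By induction, $D'\cap E_J$ is covered by
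$\lesssim(H_J/H_n)^{2d-m}$ balls of radius $\delta_J$. This gives the claim.

\medskip\noindent\textbf{Claim 2: if $y_\bb(t)\in D$ for some $t\in[1,2]^k$,
and $M$ is the node of $\bb$ at level $J$, then
$\vol(D'\cap E_J\cap MV_+)\gtrsim\delta_n^kH_J^{-d}$.}

Write $y=y_\bb$. The simplex $\Sigma=\{Mu:u\ge0,\ |u|\le1/(10\|M\|)\}$ has
volume $\gtrsim H_J^{-d}$. It lies in $y([0,1]^k)+\Sigma'$, where
$\Sigma'=\{v-y(\rho v):v\in\Sigma\}\subset\ker\rho$. So $\Sigma'$ has
$(d-k)$-dimensional volume $\gtrsim H_J^{-d}$. By Lemma~\ref{lem:fibre}(2) and
the choice of $q$, its elements have norm at most $\delta_n$. The points
\[
y(t+t')+v-y(\rho v)=y(t+t'-\rho v)+v,\qquad |t'|\le\delta_n,\quad v\in\Sigma,
\]
therefore lie in $D'$, as the left side shows. They lie in $MV_+$, as the right
side shows. Their image under $\rho$ is $t+t'$, so they lie in $E_J$. They fill
a set of the stated volume.

\medskip
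The cones of level $J$ have disjoint interiors. By the two claims, the number of
nodes as in Claim 2 is $\lesssim\delta_n^{d-k}H_n^mH_J^{d-m}$. For each branch,
the parameters $t$ with $y_\bb(t)\in D$ have measure at most $C\delta_n^k$.
Hence
\[
\mu(D)\lesssim\delta_n^dH_n^m=\delta_n^{d-m/2}.
\]
A radius $\delta\in[\delta_{n+1},\delta_n]$ satisfies $\delta_n\le\delta^{1/r}$.
The mass distribution principle gives $\dim_HE(r)\ge(d-m/2)/r$.

Finally, $Z_2E(r)\subset V^\flat$ by \eqref{eq:Z}. By Lemmas~\ref{lem:assoc}
and~\ref{lem:fibre}(3), $LZ_2E(r)\subset\cN_k(\pi_0)$. Let $r\downarrow1$.
\end{proof}

\section{Short saddle connections and the upper bound}\label{sec:upper}

Let $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $\Sigma$ now denote the set
of zeros. Let $\cC_{m,\epsilon}$ be the set of $X\in\cC$ that have $m$ disjoint
saddle connections, independent in $H_1(X,\Sigma;\R)$, each lying on a geodesic
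representative of a simple closed curve of extremal length at most $\epsilon$.
This is a subset of the set with the same name in \cite{EMR}.

\begin{theorem}[{\cite[Theorem 1.5]{EMR}}]\label{thm:EMR}
For every $\delta>0$ there are $\epsilon>0$ and $R_0$ with the following
property. For $R\ge R_0$, $m\ge1$ and $0\le\theta\le1$, at most
$e^{(d-m\theta+\delta)R}$ closed $g_t$-orbits in $\cC$ of area one and length at
most $R$ spend at least a fraction $\theta$ of their time in $\cC_{m,\epsilon}$.
\end{theorem}

\subsection{Degenerations}
Let $(X_n,\omega_n)\in\cC$ have area bounded above and below. After passing to a
subsequence and choosing markings, $X_n$ converges to a stable curve by pinching
a multicurve $\Gamma$, possibly empty. On each component $Y$ we may assume that
$\omega_n$ converges away from the nodes to a form $\omega_Y$. This form has
finite area, so it is holomorphic.

Call $Y$ \emph{large} if $\omega_Y\ne0$; it then has positive genus. Call a flat
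cylinder with core in $\Gamma$ \emph{large} if its area is bounded below. We may
assume that the other such cylinders have area tending to zero. Let $\cG_n$ be
the union of the saddle connections on geodesic representatives of the curves of
$\Gamma$. They are pairwise disjoint, and their lengths tend to zero.

\begin{lemma}\label{lem:parts}
For each $\eta>0$, every large $Y$ contains a compact connected set $Y^\circ$,
avoiding the nodes and zeros, such that the following hold for large $n$.
\begin{enumerate}
\item The sets $Y^\circ$ and the large cylinders cover all but $\eta$ of the
area.
\item They lie in distinct components of $X_n\setminus\cG_n$, and the component
containing $Y^\circ$ is homotopic into $Y$.
\end{enumerate}
Moreover, $\Gamma$ and the large parts do not change if the $X_n$ are replaced
by uniformly bi-Lipschitz surfaces.
\end{lemma}

\begin{proof}
Around each node choose a plumbing annulus whose boundary circles have flat
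length less than $\eta'$. The flat length of the concentric circles is a convex
function of the logarithm of the radius. So every point of the annulus lies on a
loop of length less than $\eta'$ in the class of the pinched curve. If the point
is farther than $\eta'$ from $\Sigma$, this loop straightens to a closed regular
geodesic through the point. The $\eta'$-neighbourhood of $\Sigma$ has area
$O(\eta'^2)$. Thus the annuli lie in the flat cylinders up to small area.
Outside the annuli the forms converge. This proves (1).

Each cylinder is itself a component of $X_n\setminus\cG_n$. Each $Y^\circ$ stays
at a definite distance from $\Sigma$, so it avoids $\cG_n$. A closed curve in a
component of $X_n\setminus\cG_n$ has zero geometric intersection with $\Gamma$.
So the fundamental group of that component fixes a vertex of the tree dual to
$\Gamma$. We may take $Y^\circ$ to carry the homology of $Y$. Then the vertex
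for the component containing $Y^\circ$ is $Y$. This proves (2).

Bi-Lipschitz maps change extremal and flat lengths by bounded factors. A
component $Y$ is large exactly when some homotopy class in $Y$ has flat length
bounded below. By the proof of (1), a cylinder is large exactly when loops of
length $o(1)$ in its class cover a definite area. These conditions are
preserved.
\end{proof}

\begin{proposition}\label{prop:short}
Suppose that the vertical flow of $X\in\cC$ is minimal and that area has $k\ge2$
ergodic components. Put $m=m(\cC,k)$. For all $K$ and $\epsilon$ there is $t_0$
such that every surface of $\cC$ which is $K$-bi-Lipschitz to some $g_tX$ with
$t\ge t_0$ lies in $\cC_{m,\epsilon}$.
\end{proposition}

\begin{proof}
Otherwise there are $t_n\to\infty$ and surfaces $X'_n\notin\cC_{m,\epsilon}$
that are $K$-bi-Lipschitz to $X_n=g_{t_n}X$. Pass to a subsequence as above. Let
$a$ be the number of large components. Let $b$ be the number of homology
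classes, up to sign, among the cores of the large cylinders.

\medskip\noindent\textbf{Claim 1: $k\le a+b$.}

Let $\chi_i$ be the indicator functions of the ergodic components. They are
invariant under the vertical flow. The horizontal flow $h_s$ of $X_n$ is that of
$X$ at time $e^{-t_n}s$. By strong continuity,
\[
\sup_{|s|\le1}\|\chi_i\circ h_s-\chi_i\|_{L^1(X_n)}\longrightarrow0 .
\]
Covering $Y^\circ$ by overlapping rectangles, we see that $\chi_i$ is
asymptotically constant on it in $L^1$.

The core of a large cylinder has horizontal holonomy $u$ with $0<|u|\le1$, by
minimality. On the cylinder, $\chi_i$ is a function of the horizontal coordinate
modulo $u$. The height of the cylinder tends to infinity, so most horizontal
unit segments that start in it stay in it. Hence $\chi_i$ is asymptotically
constant there too. Its mean is the ratio of the periods of the closed forms
$\chi_i\,dx$ and $dx$ on the core. So it depends only on the homology class of
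the core up to sign.

Thus each large part is asymptotically filled by one ergodic component, and
homologous cylinders are filled by the same one. By Lemma~\ref{lem:parts}(1),
every ergodic component fills some large part. This proves the claim.

\medskip
The numbers $a$ and $b$ are the same for $X_n'$, and from now on we work on
$X'_n$. It suffices to show that the saddle connections of $\cG_n$ span a space
of rank at least $m$. Since $a+b\ge2$, the multicurve $\Gamma$ is nonempty. This
settles the case $m=1$.

\medskip\noindent\textbf{Claim 2: if $\cC$ is hyperelliptic, the rank is at
least $k-1$.}

The involution preserves $\Gamma$, and hence $\cG_n$. The quotient is a sphere
with one zero and with simple poles at the images of the regular Weierstrass
points. The image of $\cG_n$ consists of loops at the zero and segments from the
zero to poles.

Each large part contains a closed regular geodesic, and the maximal cylinder
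about it avoids $\cG_n$. This cylinder contains a regular Weierstrass point.
Indeed, a closed geodesic on the sphere that misses the poles bounds a disc
without the zero, and by Gauss--Bonnet that disc is a folded cylinder with two
poles. So there are regular Weierstrass points $P_1,\dots,P_k$ in distinct
components of $X'_n\setminus\cG_n$. These components are invariant under the
involution, so the images of the $P_i$ are pairwise separated by the loops.

Join the image of $P_1$ to that of $P_i$ by an arc avoiding the other
singularities. Its preimage is a closed curve in $X_n'\setminus\Sigma$. This
curve crosses a lift of a loop an odd number of times exactly when the loop
separates the two points. The graph dual to the loops is a tree. In a tree, the
paths from one vertex to $k-1$ other vertices are independent modulo $2$. So
$\cG_n$ has rank at least $k-1$ modulo $2$, and hence over $\R$.

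\medskip\noindent\textbf{Claim 3: if $\cC$ has even spin and $k=g$, the rank is
at least $2$.}

Suppose the rank is one. Saddle connections are primitive classes, so those of
$\cG_n$ can be oriented to represent a single class $\zeta$. The complementary
regions then form a cycle, each bounded by two of them (compare \cite{EMZ}).

Consider a region of genus $h$, with corner angles $\theta_1,\theta_2$ and
interior zeros of total order $j$. If its boundary is connected, the angles are
positive multiples of $2\pi$, and Gauss--Bonnet gives
$\theta_1+\theta_2+2\pi j=4\pi h$. Otherwise the angles are at least $\pi$, and
the sum is $4\pi h+2\pi$. So a region of genus zero is a cylinder. A region of
genus one with connected boundary is a \emph{slit torus}: both angles are $2\pi$
and there is no interior zero.

The spin form of a simple closed curve is $Q=\operatorname{ind}+1$ modulo $2$,
where $\operatorname{ind}$ is its turning number. The parity is
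$\sum Q(\alpha_i)Q(\beta_i)$ over a symplectic basis \cite{KZ}. A large
component of genus one contains two closed geodesics crossing once, and this
pair contributes $1$.

Suppose $\zeta$ joins distinct zeros. Then all boundaries are connected, so
$b=0$ and $a=g$. There are $g$ regions, all slit tori, and the stratum is
$\mathcal H(g-1,g-1)$. The zeros have even order, so $g$ is odd. The parity is
$g$ modulo $2$, a contradiction.

Suppose $\zeta$ is closed. Then $b\le1$, and the genera of the regions add up to
at most $g-1$. So $a=g-1$ and $b=1$, the large components are tori, and the
other regions are cylinders. In particular $Q(\zeta)=1$.

The curves of $\Gamma$ that bound a large $Y$ are small circles on a flat torus,
so $Q$ vanishes on them. Each is homologous to $0$ or $\pm\zeta$, and hence to
$0$. If the region containing $Y^\circ$ had disconnected boundary, then $\zeta$
would be carried by $Y$, by Lemma~\ref{lem:parts}(2). As $\zeta$ is orthogonal
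to all curves in $Y$, it would be a combination of those circles, which is
impossible. So this region is a slit torus.

Let $\zeta'$ be a simple closed curve that crosses every cylinder and passes
each slit torus by going closely round one end of the slit. Each of these $g-1$
detours changes the turning number by $\pm1$, so $Q(\zeta')\equiv g$. The pair
$(\zeta,\zeta')$ completes the pairs in the tori to a symplectic basis. The
parity is $(g-1)+g\equiv1$, again a contradiction.
\end{proof}

\subsection{The covering}
Fix $\pi$ with component $\cC$, and take $w$ and $\mathcal L$ from
Theorem~\ref{thm:AGY}. Let $X(\lambda,\tau)$ be the suspension with periods
$\lambda+i\tau$. Fix $\tau_0\in\Theta_\pi$ and write
$X(\lambda)=X(\lambda,\tau_0)$. Let $\Lambda$ be the compact set of $\lambda$
with direction in $\overline\Delta_w$ and $\frac12\le|\lambda|\le3$.

For $T\ge0$, let $D_T(\lambda)\subset H^1(X,\Sigma;\R)=\R^d$ be the set of
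classes of measurable closed forms
\[
a\,dx+b\,dy\ \text{ on }X(\lambda),\qquad |a|\le1,\quad |b|\le e^{-2T}.
\]
This set is convex and symmetric. For $\lambda\in\Lambda$ it contains the ball
of radius $ce^{-2T}$ and lies in the ball of radius $C$.

\begin{lemma}\label{lem:bowen}
There is $\eta>0$ such that, if $\lambda\in\Lambda$ and
$v\in\eta D_T(\lambda)$, then $g_tX(\lambda+v)$ is $4$-bi-Lipschitz to
$g_tX(\lambda)$ for $0\le t\le T$. Moreover
$\frac14D_T(\lambda)\subset D_T(\lambda+v)\subset4D_T(\lambda)$.
\end{lemma}

\begin{proof}
Represent $v$ by $a\,dx+b\,dy$ with $|a|\le\eta\le\frac12$ and
$|b|\le\eta e^{-2T}$. For $0\le s\le1$, the closed forms $(1+sa)\,dx+sb\,dy$ and
$dy$ define a translation structure with the same cone angles. Its periods are
$\lambda+sv+i\tau_0$, so by continuity it is $X(\lambda+sv)$. At time $t$, the
identity map to the structure with $s=1$ has derivative
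$\left(\begin{smallmatrix}1+a&be^{2t}\\0&1\end{smallmatrix}\right)$. Both
assertions follow.
\end{proof}

\begin{lemma}\label{lem:close}
Each concatenation $\gamma$ of loops of $\mathcal L$ defines a closed orbit
$g_tX_\gamma$ of length $R_\gamma=\log\|M_\gamma\|+O(1)$. There is $K_0$ such
that, if $\lambda\in\Lambda$ has direction in $\Delta_{\gamma w}$, then
$g_tX_\gamma$ is $K_0$-bi-Lipschitz to $g_tX(\lambda)$ for $0\le t\le R_\gamma$.
At most $CR^2$ loops with $R_\gamma\le R$ give the same closed orbit.
\end{lemma}

\begin{proof}
Take $X_\gamma=X(\lambda_\gamma,\tau_\gamma)$ of area one with
$|\lambda_\gamma|=1$, where $M_\gamma\lambda_\gamma=e^{R_\gamma}\lambda_\gamma$
and $M_\gamma\tau_\gamma=e^{-R_\gamma}\tau_\gamma$. Since $\gamma$ begins and
ends with $w$, these data lie in a fixed compact set.

Apply the deformation of Lemma~\ref{lem:bowen} boundedly many times, with $x$
and $y$ exchanged. This gives a uniformly bi-Lipschitz map
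$X(\lambda,\tau_0)\to X(\lambda,\tau_\gamma)$ that preserves $dx$. Such a map
stays uniformly bi-Lipschitz for all $t\ge0$.

At time $R_\gamma$, the surface $X(\lambda,\tau_\gamma)$ becomes
$X(e^{R_\gamma}M_\gamma^{-1}\lambda,\tau_\gamma)$. Its length vector has
direction in $\Delta_w$ and norm $\asymp1$. So there is a uniformly bi-Lipschitz
map from it to $X_\gamma$ that preserves $dy$. Such a map stays uniformly
bi-Lipschitz at all earlier times. Compose the two maps.

A surface with a chosen horizontal separatrix determines its Rauzy--Veech orbit,
and the returns of Theorem~\ref{thm:AGY} are separated by time at least $c$. So
a closed orbit of length at most $R$ yields at most $CR$ points
$(\lambda_\gamma,\tau_\gamma)$. The loop is determined by this point and by its
number of factors, which is at most $CR$.
\end{proof}

\begin{theorem}\label{thm:upper}
We have $\dim_H\cN_k(\pi)\le d-m/2$, where $m=m(\cC,k)$.
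\end{theorem}

\begin{proof}
The matrix $M_{ww}$ embeds $\cN_k(\pi)$ in itself. So it suffices to consider
the set $\cN$ of $\lambda\in M_{ww}\cN_k(\pi)$ with $1\le|\lambda|\le2$.

For $\lambda\in\cN$, let $\bar\lambda$ be the length vector of the average of
the $k$ ergodic probability measures. It lies in $\Delta_{ww}$. The map
$T_{\bar\lambda}$ is conjugate to $T_\lambda$, and area on $X(\bar\lambda)$ has
$k$ ergodic components. Lebesgue measure for $T_\lambda$ corresponds to an
invariant density $0\le f\le2k$ on $X(\bar\lambda)$. Then $\lambda$ is the class
of $f\,dx$, and so
\begin{equation}\label{eq:bary}
\lambda-\bar\lambda\in2kD_T(\bar\lambda)\qquad\text{for every }T.
\end{equation}

Fix $\delta>0$ and take $\epsilon$ from Theorem~\ref{thm:EMR}. Let $\cN(t_0)$ be
the set of $\lambda\in\cN$ for which Proposition~\ref{prop:short} holds for
$X(\bar\lambda)$ with $K=4K_0$ and this $t_0$. Countably many such sets cover
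$\cN$. Let $U_T$ be the union of the interiors of the sets
$\bar\lambda+\eta D_T(\bar\lambda)$ over $\lambda\in\cN(t_0)$. For small $\eta$
we have $U_T\subset\Lambda$.

We first bound $\vol(U_T)$. For almost every $\lambda'\in U_T$, let $\gamma$ be
the shortest concatenation with $R_\gamma\ge T$ such that the direction of
$\lambda'$ lies in $\Delta_{\gamma w}$. It has at most $CT$ factors. By
Theorem~\ref{thm:AGY}(3), the set where $R_\gamma>LT$ has volume at most
$CTe^{-c(L-1)T}$. Fix $L$, independent of $\delta$, so that this is at most
$e^{-mT}$ for large $T$.

For the other points, Lemmas~\ref{lem:bowen} and~\ref{lem:close} show that
$g_tX_\gamma\in\cC_{m,\epsilon}$ for $t_0\le t\le T$. Apply
Theorem~\ref{thm:EMR} with $R=\ell$ and $\theta=(T-t_0)/\ell$. The number of
these loops with $\ell-1<R_\gamma\le\ell$ is at most
$C\ell^2e^{(d+\delta)\ell-m(T-t_0)}$. Each accounts for volume at most
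$Ce^{-d\ell}$. Summing over $T\le\ell\le LT+1$ gives, for large $T$,
\[
\vol(U_T)\le e^{-(m-2L\delta)T}.
\]

Now choose a maximal family of points $\bar\lambda_i$ for which the sets
$\bar\lambda_i+\eta D_T(\bar\lambda_i)$ are disjoint. Every other set
$\bar\lambda+\eta D_T(\bar\lambda)$ meets one of them, and then
$D_T(\bar\lambda)\subset16D_T(\bar\lambda_i)$ by Lemma~\ref{lem:bowen}. By
\eqref{eq:bary}, the $e^{-2T}$-neighbourhood of $\cN(t_0)$ is covered by the
sets $\bar\lambda_i+CD_T(\bar\lambda_i)$. So its volume is at most
$C\vol(U_T)$. Hence $\cN(t_0)$ has upper box dimension at most
$d-m/2+L\delta$. Take the union over $t_0$, and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $m=m(\cC,k)$. Since $\cN_k(\pi)$ is a cone, we must show that it has
dimension $d-m/2$. Theorem~\ref{thm:upper} gives the upper bound. For the
splitting of Proposition~\ref{prop:exist}, Theorem~\ref{thm:lower} gives
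$\dim_H\cN_k(\pi_0)\ge d-m/2$. It remains to see that $\pi_0$ belongs to $\cC$.

We know this when $\cC$ is hyperelliptic or $k=2$. In the other cases $m<k-1$,
because nonhyperelliptic even components exist only for $g\ge4$.
Theorem~\ref{thm:upper} then shows that $\pi_0$ is not hyperelliptic. It has the
zeros and the parity of $\cC$, so it belongs to $\cC$ by \cite{KZ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directions}]
We pass to directions by slicing, as in \cite{AC}. The horocycle flow $u_s$ acts
by $(\lambda,\tau)\mapsto(\lambda+s\tau,\tau)$. The vertical directions of the
surfaces $u_sX$ parametrize smoothly all nonhorizontal directions of $X$.

Every surface without horizontal or vertical saddle connections has the form
$X(\lambda,\tau)$ for a permutation $\pi'$ in the extended Rauzy class
\cite{Ve2}. So for almost every $X$, the set $\Theta_k(X)$ is covered by
countably many smooth copies of slices $\cN_k(\pi')\cap(\lambda+\R\tau)$, where
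$X(\lambda,\tau)=u_sX$ for a rational $s$. For fixed $\tau$, almost every line
parallel to $\tau$ meets a set of dimension $d-m/2$ in dimension at most $1-m/2$
if $m\le2$, and misses it if $m\ge3$ \cite[Chapter 7]{Mat}. This gives the upper
bounds.

Let $m=1$ and $0<\eta<1/2$. The proof of Theorem~\ref{thm:lower} gives a compact
subset of $\cN_k(\pi_0)$ of dimension greater than $d-\frac12-\eta$. By the
slicing theorem \cite[Chapter 10]{Mat}, for almost every $\tau$, a set of lines
parallel to $\tau$ of positive measure meets it in dimension at least
$\frac12-\eta$. Only countably many directions contain a saddle connection. So
$\dim_H\Theta_k(X)\ge\frac12-\eta$ on a set of positive measure. This dimension
is $\mathrm{SL}_2(\R)$-invariant, and hence constant almost everywhere by
ergodicity \cite{Ma1,Ve2}. Let $\eta\to0$.
\end{proof}

\begin{thebibliography}{CheM}
\bibitem[AC]{AC} J. S. Athreya and J. Chaika, \emph{The Hausdorff dimension of
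non-uniquely ergodic directions in $H(2)$ is almost everywhere $1/2$}, Geom.
Topol. 19 (2015).
\bibitem[AGY]{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential
mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).
\bibitem[CM]{CM} J. Chaika and H. Masur, \emph{The set of non-uniquely ergodic
$d$-IETs has Hausdorff codimension $1/2$}, Invent. Math. 222 (2020).
\bibitem[CSW]{CSW} J. Chaika, J. Smillie and B. Weiss, \emph{Tremors and
horocycle dynamics on the moduli space of translation surfaces},
arXiv:2004.04027.
\bibitem[Ch]{Ch} Y. Cheung, \emph{Hausdorff dimension of the set of nonergodic
directions}, Ann. of Math. 158 (2003).
\bibitem[CheM]{CheM} Y. Cheung and H. Masur, \emph{Minimal non-ergodic
directions on genus-2 translation surfaces}, Ergodic Theory Dynam. Systems 26
(2006).
\bibitem[EMZ]{EMZ} A. Eskin, H. Masur and A. Zorich, \emph{Moduli spaces of
Abelian differentials: the principal boundary, counting problems, and the
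Siegel--Veech constants}, Publ. Math. IH\'ES 97 (2003).
\bibitem[EMR]{EMR} A. Eskin, M. Mirzakhani and K. Rafi, \emph{Counting closed
geodesics in strata}, Invent. Math. 215 (2019).
\bibitem[Fi]{Fi} J. Fickenscher, \emph{Self-inverses, Lagrangian permutations
and minimal interval exchange transformations with many ergodic measures},
arXiv:1202.4035.
\bibitem[Ka]{Ka} A. Katok, \emph{Invariant measures of flows on oriented
surfaces}, Soviet Math. Dokl. 14 (1973).
\bibitem[Ke]{Ke} M. Keane, \emph{Non-ergodic interval exchange transformations},
Israel J. Math. 26 (1977).
\bibitem[KZ]{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the
moduli spaces of Abelian differentials with prescribed singularities}, Invent.
Math. 153 (2003).
\bibitem[Ma1]{Ma1} H. Masur, \emph{Interval exchange transformations and
measured foliations}, Ann. of Math. 115 (1982).
\bibitem[Ma2]{Ma2} H. Masur, \emph{Hausdorff dimension of the set of nonergodic
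foliations of a quadratic differential}, Duke Math. J. 66 (1992).
\bibitem[MS]{MS} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of
nonergodic measured foliations}, Ann. of Math. 134 (1991).
\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean
Spaces}, Cambridge University Press, 1995.
\bibitem[McM]{McM} C. McMullen, \emph{Diophantine and ergodic foliations on
surfaces}, J. Topol. 6 (2013).
\bibitem[Sa]{Sa} E. A. Sataev, \emph{The number of invariant measures for flows
on orientable surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. 39 (1975).
\bibitem[Ve1]{Ve1} W. Veech, \emph{Interval exchange transformations}, J.
Analyse Math. 33 (1978).
\bibitem[Ve2]{Ve2} W. Veech, \emph{Gauss measures for transformations on the
space of interval exchange maps}, Ann. of Math. 115 (1982).
\bibitem[Ve3]{Ve3} W. Veech, \emph{Moduli spaces of quadratic differentials}, J.
Analyse Math. 55 (1990).
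\bibitem[Wei]{Wei} Y. Wei, \emph{Hausdorff dimension of nonergodic directions in
higher genus via effective equidistribution}, arXiv:2611.07833.
\bibitem[WY]{WY} Y. Wei and P. Yang, \emph{Hausdorff dimension of non-uniquely
ergodic directions in eigenform loci}, arXiv:2607.24181.
\bibitem[Zo]{Zo} A. Zorich, \emph{Explicit Jenkins--Strebel representatives of
all strata of Abelian and quadratic differentials}, J. Mod. Dyn. 2 (2008).
\end{thebibliography}
\end{document}
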